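# Categorical Saito theory and the ADE classification of Calabi–Yau categories without moduli

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the connected, smooth, proper, $\mathbb Z/2$-graded Calabi–Yau categories without moduli, assuming Hodge-to-de Rham degeneration. This assumption is automatic when the Hochschild cohomology is even. The categories in question are exactly the categories of matrix factorizations of the simple singularities. The key observation is that deformations of the symmetric square of a category control how two of its critical values can collide. As a corollary, the Frobenius manifolds of the non-simply-laced Coxeter groups do not come from categories.

## 1. Introduction

Let $A$ be a smooth, proper, $\mathbb Z/2$-graded Calabi–Yau dg algebra over $\mathbb C$. If its Hodge-to-de Rham spectral sequence degenerates, then its versal deformation carries a Variation of Semi-infinite Hodge Structures (VSHS). For the category $\mathsf{MF}(W)$ of matrix factorizations of an isolated singularity, Tu [Tu] identified this VSHS with that of Saito. One may therefore regard any such $A$ as a noncommutative singularity, and ask which theorems of singularity theory survive when there is no function $W$.

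Arnold [Arn] showed that the singularities without moduli are those of types $A$, $D$, $E$. The same list is expected to classify the minimal $N=2$ theories in two dimensions, whether or not they are given by a potential [VW], [CV]. The main result of this paper is such a classification for categories.

**Simple categories.** A *deformation* $\mathscr A$ of $A$ over a complete local ring $(R,\mathfrak m)$ is a curved $A_\infty$ structure $(m_n)_{n\ge0}$ on $A\hat\otimes R$ that reduces to $A$. Its *Euler class* is
$$U=\tfrac12\Big[\sum_n(2-n)m_n\Big]\in HH^{\rm ev}(\mathscr A).$$
Cap product with $U$ is the leading term of the $u$-connection of the VSHS. We call $\mathscr A$ *$\mu$-constant* if $U$ is nilpotent. We call $A$ *simple* if every $\mu$-constant deformation over $\mathbb C[[t]]$ is trivial.

For the deformation of $\mathsf{MF}(W)$ given by an unfolding $\mathscr W$, the eigenvalues of $U$ are, up to sign, the critical values of $\mathscr W$ [Tu]. In that case these notions are the classical ones.

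**Theorem 1.1.** *Let $A$ be a connected, smooth, proper, $\mathbb Z/2$-graded Calabi–Yau dg algebra whose Hodge-to-de Rham spectral sequence degenerates. Then $A$ is simple if and only if it is Morita equivalent to $\mathsf{MF}(W)$ for a singularity $W$ of type $A_k$, $D_k$, $E_6$, $E_7$ or $E_8$.*

By Knörrer periodicity, only the Dynkin type of $W$ and the parity of its number of variables matter. The theorem assumes no $\mathbb Z$-grading, stability condition, integral lattice or generic semisimplicity.

Degeneration is the Kontsevich–Soibelman conjecture recalled in [Tu, Section 2], and we do not prove it here. It holds for parity reasons when $HH^{\rm odd}(A)=0$. Thus the theorem is unconditional in the setting of [Tu].

**Earlier work.** The closest result concerns only the base of the deformation. Building on Givental [Giv], Hertling [Her] proved that simple F-manifolds with Frobenius tangent algebra are orbit spaces of finite Coxeter groups. We use his theorem. Its list also contains $B_k$, $F_4$, $H_3$, $H_4$ and $I_2(m)$, all of which carry Frobenius structures, so the VSHS axioms cannot exclude them. Nor does it say whether the base determines the category.

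On the categorical side, Kikuta–Ouchi–Takahashi [KOT] characterized Dynkin quivers in the $\mathbb Z$-graded setting, assuming a stability condition of global dimension less than one.

**The symmetric square.** The extra Coxeter groups are excluded by the following result, which applies whether or not $A$ is simple.

**Theorem 1.2.** *Let $A$ be smooth, proper and Calabi–Yau with $HH^{\rm odd}(A)=0$, and let $\mathscr A$ be its versal deformation over $R$. Let $\mathcal O$ be the completed local ring of $R$ at a height one prime. Suppose that $HH^*(\mathscr A)\otimes_R\mathcal O$ has a direct factor $\mathcal O[y]/(y^2-\delta)$, with $\delta$ a nonzero non-unit. Then $\delta$ is a uniformizer.*

For the F-manifold $I_2(m)$, the order of $\delta$ is $m-2$. So only $m=3$ can occur.

The non-simply-laced Frobenius manifolds are known to be singular in genus one [DZ], [Str]. Costello [Cos] showed that higher genus Gromov–Witten theory is encoded in the genus zero theory of symmetric products. These two facts suggest studying $(A\otimes A)\rtimes S_2$. The proof itself uses only Hochschild cohomology and the flatness of Getzler's connection.

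**Recovering the potential.** To pass from the base back to the category, we construct $W$ by a Legendre transform. This step is guided by the Kapustin–Rozansky picture [KR] of families of $\mathbb Z/2$-graded categories as branes in a cotangent bundle. We also obtain the following.

**Corollary 1.3.** *Let $A$ be smooth, proper and Calabi–Yau with $HH^{\rm odd}(A)=0$. If its F-manifold is that of an irreducible finite Coxeter group, then the group has type $A$, $D$ or $E$, and $A$ is Morita equivalent to $\mathsf{MF}(W)$ with $W$ of that type.*

**Organization of the paper.** Section 2 collects what we need from deformation theory. Section 3 constructs the potential. Theorem 1.2 is proved in Section 4, and Theorem 1.1 and Corollary 1.3 in Section 5.

**Conventions.** Everything is $\mathbb Z/2$-graded and $\mathbb C$-linear. Hochschild complexes are normalized and $\mathfrak m$-adically completed, as in [Tu]. The algebra $A$ is *connected* if $HH^{\rm ev}(A)$ is local. We write $\mathsf{Cl}$ for the Clifford algebra on one odd generator.

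A smooth proper $A$ is *Calabi–Yau of parity $N$* if $A\simeq A^*[N]$ as bimodules. Equivalently, cap product with some $\Omega\in HH_N(A)$ is an isomorphism $HH^*(A,M)\to HH_*(A,M)$ for all bimodules $M$. In this case $HH^*(A)$ is a supercommutative Frobenius algebra with even pairing.

By homological perturbation, a complex $V\hat\otimes R$ with continuous $R$-linear differential is homotopy equivalent to $H(V)\hat\otimes R$ with a differential vanishing modulo $\mathfrak m$. In particular, a map of such complexes is a homotopy equivalence if it is a quasi-isomorphism modulo $\mathfrak m$. We refer to this as Nakayama's lemma.

## 2. Versal deformations and canonical coordinates

In this section $A$ is smooth, proper and Calabi–Yau, and its Hodge-to-de Rham spectral sequence degenerates. The results are essentially known (compare [KKP], [AT], [Tu]). We prove them in the form needed later.

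**Deformations.** Deformations of $A$ are Maurer–Cartan elements of the Hochschild dg Lie algebra. A deformation is trivial if it is gauge equivalent to the constant one. These notions are Morita invariant [Kel2]. We put $B=HH^{\rm ev}(\mathscr A)$ and write
$$\kappa:\mathsf{Der}(R)\to B,\qquad \kappa(X)=[X(m)]$$
for the Kodaira–Spencer map.

Getzler [Get] defines operators
$$\nabla_X=X-u^{-1}\iota(X(m))$$
on the periodic cyclic complex of $\mathscr A$, where $\iota$ is the cap product modulo $u$. They commute with the differential and induce a flat connection on homology. See [Tu, Section 2] for the present setting.

**Lemma 2.1.** *Let $R$ be a power series ring, or its quotient by $\mathfrak m^{n+1}$. For every deformation $\mathscr A$ over $R$, the module $HC^-_*(\mathscr A)$ is free over $R[[u]]$. The module $HH^*(\mathscr A)$ is free over $R$ and commutes with base change, and $HH_*(\mathscr A)$ is free of rank one over it.*

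*Proof.* The negative cyclic complex is homotopy equivalent to $HH_*(A)\otimes R[[u]]$ with a differential $D(t,u)$. Degeneration means that $D(0,u)=0$. Transferring $u\nabla_{\partial_i}$ gives matrices $\Gamma_i$ over $R[[u]]$ with
$$u\,\partial_iD+[\Gamma_i,D]=0.$$
In the truncated case this holds modulo $\mathfrak m^n$. The term of $D$ of lowest order in $t$ therefore has vanishing partial derivatives, so $D=0$.

Hence $\Omega$ lifts to a Hochschild cycle of $\mathscr A$. By Nakayama's lemma, cap product with the lift is a homotopy equivalence from cochains to chains. All the claims follow. ∎

A *cdg deformation* is one with undeformed product and with $m_n=0$ for $n\geq3$. It consists of an odd derivation $d$ and an even element $c$ vanishing modulo $\mathfrak m$, with $d^2=[c,-]$ and $dc=0$.

**Lemma 2.2.** *Let $\mu=\dim HH^{\rm ev}(A)$. There is a deformation over $R=\mathbb C[[t_1,\dots,t_\mu]]$ which is versal, meaning that $\kappa$ is an isomorphism. If $A$ is semi-free, it can be chosen to be a cdg deformation.*

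*Proof.* Start with the universal first order deformation. Suppose that $\frac12[m,m]\equiv o$ modulo $\mathfrak m^{n+2}$, with $o$ homogeneous of degree $n+1$ in $t$. Then $[m,\partial_im]\equiv\partial_io$ modulo $\mathfrak m^{n+1}$. So $[\partial_io]$ lies in the image of the connecting map
$$HH^*(\mathscr A/\mathfrak m^n)\to HH^*(A)\otimes\mathfrak m^n/\mathfrak m^{n+1}.$$
This map vanishes by Lemma 2.1. Hence $[o]=0$, and the deformation extends to the next order.

For semi-free $A$, the elements and derivations of $A$ form a quasi-isomorphic dg Lie subalgebra of the Hochschild complex. We can carry out the construction inside it. ∎

Every deformation is gauge equivalent to a pull-back of the versal one. The *F-manifold of $A$* is $\operatorname{Spf}R$, with the product on $\mathsf{Der}(R)$ transported from $B$.

**Canonical coordinates.** The next statement does not require versality.

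**Proposition 2.3.** *Suppose $HH^{\rm odd}(A)=0$. Let $\mathscr A$ be a deformation over a power series ring $R$ with fraction field $F$. In every étale direct factor of $B\otimes_RF$ we have*
$$\kappa(X)=X(U),\qquad\text{and in particular}\qquad \partial_i\,\kappa(\partial_j)=\partial_j\,\kappa(\partial_i).$$
*Here derivations are extended uniquely to the étale factor.*

*Proof.* We prove the second identity first. In a basis of $HC^-_*(\mathscr A)$, write
$$\nabla_{\partial_i}=\partial_i-u^{-1}C_i+\Gamma_i+O(u),$$
where $C_i$ is the action of $\kappa(\partial_i)$. The coefficient of $u^{-1}$ in the curvature gives
$$\partial_iC_j-\partial_jC_i+[\Gamma_i,C_j]-[\Gamma_j,C_i]=0.$$

Let $\pi$ be a primitive idempotent of the étale factor over $\bar F$. By Lemma 2.1 it acts as a rank one projector, and it commutes with every $C_j$. Hence $\operatorname{tr}(\pi[\Gamma_i,C_j])=0$. Also $\operatorname{tr}((\partial_i\pi)C_j)=0$, because $\partial_i\pi$ is off-diagonal with respect to $\pi$. Therefore $\partial_i\operatorname{tr}(\pi C_j)=\partial_j\operatorname{tr}(\pi C_i)$, which is the second identity.

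Now consider the family $s^{2-n}m_n$ over $R[[s-1]]$. Multiplying $n$-cochains by $s^n$ identifies its Hochschild cohomology ring with $B[[s-1]]$. The Kodaira–Spencer classes of $\partial_i$ and $\partial_s$ become $s^2\kappa(\partial_i)$ and $2sU$. The second identity for this pair reads $\kappa(\partial_i)=\partial_iU$. ∎

## 3. Curved modules and the Legendre transform

In this section we prove the following criterion.

**Theorem 3.1.** *Let $A$ be connected, smooth, proper and Calabi–Yau, with $HH^{\rm odd}(A)=0$. Let $\mathscr A$ be a cdg deformation over $S=\mathbb C[[\xi_1,\dots,\xi_n]]$. Suppose that the classes $\kappa_i=\kappa(\partial/\partial\xi_i)$ generate the maximal ideal of $B=HH^*(\mathscr A)$. Then $A$ is Morita equivalent to $\mathsf{MF}(W)$ for an isolated singularity $W$.*

The ring $B$ is finite and free over $S$, hence Cohen–Macaulay of dimension $n$. So the $\kappa_i$ form a regular sequence.

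**Modules.** We use a small part of the theory in [Pos]. Let $\mathscr A=(A[[z]],d,c)$ be any cdg deformation over a power series ring. A left module has a differential whose square is $c$. Call it *cofibrant* if its underlying graded module is $\bar M[[z]]$ and its reduction $\bar M$ is a semi-free dg $A$-module.

Let $\mathsf D(\mathscr A)$ be the homotopy category of cofibrant modules. It is triangulated, and completed direct sums are coproducts. By Nakayama's lemma, $M\simeq0$ exactly when $\bar M$ is acyclic. By Keller's theorem [Kel1], a compact generator identifies $\mathsf D(\mathscr A)$ with the derived category of its endomorphism dg algebra. In particular, any two compact generators have Morita equivalent endomorphism algebras.

**Stabilization.** Let $z_1,\dots,z_r$ be some of the coordinates of the base. Let $L$ be a cofibrant module over $\mathscr A/(z)$. A *stabilization* of $L$ is an $\mathscr A$-module of the form
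$$L^{\rm st}=\big(L[[z]]\otimes\Lambda(\theta_1,\dots,\theta_r),\ \ D_{-1}+D_0+D_1+\cdots\big).$$
Here $D_{-1}=\sum z_i\,\partial/\partial\theta_i$, the operator $D_0$ acts on $L[[z]]$ and lifts $d_L$, and $D_j$ raises the exterior degree by $j$.

Stabilizations exist by the Shamash–Eisenbud construction. Choose $D_0$, write $c-D_0^2=\sum z_io_i$, and put $D_1=\sum\theta_io_i$. For $j\geq1$ we must then solve
$$[D_{-1},D_{j+1}]=-\sum_{a+b=j,\ a,b\geq0}D_aD_b.$$
The right side is $\mathscr A$-linear, and it commutes with $D_{-1}$ by the Bianchi identity. The equation is solvable because the endomorphism complex of a Koszul resolution has no cohomology in positive exterior degree.

The class $[o_i]\in H\operatorname{End}(L)$ is the obstruction to extending $L$ to first order in $z_i$.

**Lemma 3.2.** *For cofibrant $M$ the following hold.*

1. *The projection $L^{\rm st}\to L$ induces a surjective quasi-isomorphism $\operatorname{Hom}(M,L^{\rm st})\to\operatorname{Hom}(M,L)$.*
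2. *There is a natural quasi-isomorphism $\operatorname{Hom}(L^{\rm st},M)\to\operatorname{Hom}(L,M/(z))[r]$.*
3. *The Koszul complex of the classes $[o_i]$ on $H\operatorname{End}(L)$ is the first page of a finite spectral sequence converging to $H\operatorname{End}(L^{\rm st})$.*
4. *If $\bar M$ is perfect and $H\operatorname{End}(M)$ is finite dimensional, then $M$ is compact.*

*Proof.* The map in (2) restricts to the top exterior power and reduces modulo $(z)$. Statements (1) and (2) follow from the exactness of the Koszul complex, since the remaining terms of the differential have higher order for a finite filtration. For (3), use (1) and filter $\operatorname{Hom}(L^{\rm st},L)$ by exterior degree.

For (4), let $z$ denote all the coordinates. For large $k$, each $z_i^k$ is null-homotopic on $M$. So $M$ is a summand of its tensor product $M_k$ with the Koszul complex of the $z_i^k$. Up to shift, $\operatorname{Hom}(M_k,M')$ is naturally quasi-isomorphic to $\operatorname{Hom}(M,M')/(z_i^k)$. The latter has a finite filtration with quotients $\operatorname{Hom}_A(\bar M,\bar M')$. Hence its cohomology commutes with coproducts in $M'$. ∎

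**Forgetting the base.** Let $\mathscr A$ be a cdg deformation of a proper algebra $A$ over $S$. Put $K=A^{\rm st}$ and $\mathscr E=\operatorname{End}(K)$, regarded as a dg algebra over $\mathbb C$. By Lemma 3.2(2), $K$ is a compact generator of $\mathsf D(\mathscr A)$ and $\mathscr E$ is proper.

Let $\mathscr A^e=\mathscr A\hat\otimes_{\mathbb C}\mathscr A^{\rm op}$, a deformation over $\mathbb C[[\xi,\xi']]$. The completed $S$-linear bar resolution $\mathscr P$ of $\mathscr A$ is cofibrant over $\mathscr A^e/(\xi-\xi')$. Let $\Delta=\mathscr P^{\rm st}$.

**Lemma 3.3.** *The category $\mathsf D(\mathscr A^e)$ is equivalent to the derived category of $\mathscr E$-bimodules, and $\Delta$ corresponds to the diagonal bimodule.*

*Proof.* Let $K^\vee=\operatorname{Hom}_{\mathscr A}(K,\mathscr A)$. Up to shift, $K\hat\otimes K^\vee$ is a stabilization of $A\otimes A^{\rm op}$, hence a compact generator. Its endomorphism algebra is $\mathscr E\hat\otimes\mathscr E^{\rm op}$. The completion does not affect cohomology, because $\mathscr E$ is continuously homotopy equivalent to its finite dimensional cohomology. Finally,
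$$\operatorname{Hom}(K\hat\otimes K^\vee,\Delta)\simeq\operatorname{Hom}(K\hat\otimes K^\vee,\mathscr A)=K^\vee\otimes_{\mathscr A}K=\mathscr E.\qquad∎$$

**Proposition 3.4.** *Under the hypotheses of Theorem 3.1, and after replacing $\mathscr A$ by $\mathscr A\otimes\mathsf{Cl}$ if necessary, $\mathsf D(\mathscr A)$ has a compact generator $G$ with $H\operatorname{End}(G)=\mathbb C$.*

*Proof.* We first show that $\mathscr E$ is smooth and $HH^*(\mathscr E)=\mathbb C$. We have $H\operatorname{End}(\mathscr P)=B$. Lift the differential of $\mathscr P$ by moving the parameter in the leftmost tensor factor only. Then $o_i$ is, up to sign, the endomorphism defined by the cochain $\partial_ic+\partial_id$. So $[o_i]=\pm\kappa_i$, and Lemma 3.2(3) gives
$$H\operatorname{End}(\Delta)=B/(\kappa_1,\dots,\kappa_n)=\mathbb C.$$
The reduction of $\Delta$ is perfect because $A$ is smooth. Thus $\Delta$ is compact by Lemma 3.2(4), and Lemma 3.3 gives the claim.

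Next we show that $\mathscr E$ is Calabi–Yau. The space $HH^*(A,A^*)$ lies in one parity. So the isomorphism $A\simeq A^*[N]$ lifts to a closed map $\mathscr P\to\operatorname{Hom}_S(\mathscr A,S)[N]$. Applying $K^\vee\otimes_{\mathscr A}-\otimes_{\mathscr A}K$ and Nakayama's lemma gives a bimodule equivalence $\mathscr E\simeq\operatorname{Hom}_S(\mathscr E,S)[N]$.

As a complex of $S$-modules, $\mathscr E$ is homotopy equivalent to a finite free complex with finite length cohomology. Local duality therefore gives
$$\operatorname{Hom}_S(\mathscr E,S)\simeq\operatorname{Hom}_S(\mathscr E,H^n_{\mathfrak m}(S))[n]\simeq\mathscr E^*[n].$$
These equivalences come from maps in the second argument, so they respect the bimodule structures.

It follows that the Serre functor on perfect $\mathscr E$-bimodules is a shift. The diagonal is an exceptional object, and its left and right orthogonals agree. So it generates a direct factor of this category. Since $HH^*(\mathscr E\otimes\mathscr E^{\rm op})=\mathbb C$ has no nontrivial idempotents, that factor is everything.

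Thus the free bimodule is a sum of shifts of the diagonal, and $H(\mathscr E)\otimes H(\mathscr E)^{\rm op}$ is a matrix superalgebra. So $H(\mathscr E)$ is a simple superalgebra. After tensoring with $\mathsf{Cl}$ if necessary, it is a matrix superalgebra. A rank one idempotent then splits off the required summand $G$ of $K$. ∎

**Proof of Theorem 3.1.** Tensoring with $\mathsf{Cl}$ is an involution on Morita classes, and it takes $\mathsf{MF}(W)$ to $\mathsf{MF}(W+x_0^2)$. So we may assume that $G$ exists. Consider the cdg deformation
$$\mathscr B=\Big(A[[\xi,x]],\ d,\ c+\sum_i x_i\xi_i\Big).$$
We compute $\mathsf D(\mathscr B)$ using two compact generators.

*The first generator.* Let $G_1$ be a stabilization of $A[[x]]$ with respect to $\xi$. Its obstruction classes are $x_i+a_i$, where $a_i=[\partial_ic(0)]\in H(A)$. The class $a_i$ is the image of $\kappa_i$, so it is central and nilpotent. Hence the $x_i+a_i$ form a regular sequence on $H(A)[[x]]$, with quotient $H(A)$.

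By Lemma 3.2(1) and (3), composition with the projection $G_1\to A[[x]]$ gives quasi-isomorphisms
$$A^{\rm op}\longrightarrow\operatorname{Hom}(G_1,A[[x]])\longleftarrow\operatorname{End}(G_1).$$
The second is surjective. Their fiber product is therefore a dg algebra quasi-isomorphic to both $A^{\rm op}$ and $\operatorname{End}(G_1)$. By Lemma 3.2(2) and (4), $G_1$ is a compact generator.

*The second generator.* There exist an odd $\eta\in(x)\operatorname{End}(G)[[x]]$ and a series $W\in(x)\mathbb C[[x]]$ with
$$(d_G+\eta)^2=c+\sum_i x_i\xi_i-W(x).$$
Indeed, at each order in $x$ the error is an even cocycle of $\operatorname{End}(G)$, hence a scalar plus a coboundary. We absorb the scalar into $W$ and the coboundary into $\eta$.

Let $\mathbb C^{\rm st}$ be the Koszul matrix factorization of $W$, and put
$$G_2=\mathbb C^{\rm st}\otimes_{\mathbb C[[x]]}(G[[x]],d_G+\eta).$$
This $\mathscr B$-module is a stabilization of $G$ with respect to $x$. By Lemma 3.2(2) it is a compact generator. The algebra map $\operatorname{End}(\mathbb C^{\rm st})\to\operatorname{End}(G_2)$ is a quasi-isomorphism modulo $(x)$, hence a quasi-isomorphism.

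So $A^{\rm op}$ is Morita equivalent to $\operatorname{End}(\mathbb C^{\rm st})$. Since $A\not\simeq0$, we have $W\in(x)^2$.

To see that the singularity is isolated, apply Lemma 3.3 to the deformation $(\mathbb C[[x]],0,W)$ of $\mathbb C$. There $\operatorname{Hom}(\Delta,\mathbb C[[x]])$ is exactly the Koszul complex of the $\partial_iW$. Its cohomology is $HH^*(A^{\rm op})$, so $\mathsf{Jac}(W)$ is finite dimensional.

By Dyckerhoff [Dyc], $\mathbb C^{\rm st}$ generates $\mathsf{MF}(W)$. Hence $A$ is Morita equivalent to $\mathsf{MF}(W)^{\rm op}\simeq\mathsf{MF}(-W)$. ∎

## 4. The symmetric square and double points

In this section we prove Theorem 1.2. By Lemma 2.2 we may take $\mathscr A$ to be a cdg deformation. Tensoring with $\mathsf{Cl}$ changes the Calabi–Yau parity and preserves $B$ and $\kappa$. So we may assume that the parity is even.

**Hochschild cohomology of the symmetric square.** Put
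$$\mathscr A^2=\mathscr A\hat\otimes_R\mathscr A,\qquad \mathscr A^{[2]}=\mathscr A^2\rtimes S_2,$$
and let $g\in S_2$ be the transposition. We denote the central fibers by $A^2$ and $A^{[2]}$.

**Lemma 4.1.** *The algebra $A^{[2]}$ is smooth, proper and Calabi–Yau, and its Hochschild cohomology is even. As an $S_2$-graded ring,*
$$HH^*(\mathscr A^{[2]})=(B\otimes_RB)^{S_2}\oplus B\sigma.$$
*Here $B\sigma$ is free of rank one over $B$, and the first summand acts on it through the multiplication map. The Kodaira–Spencer map is $X\mapsto\kappa(X)\otimes1+1\otimes\kappa(X)$.*

*Proof.* In characteristic zero, smoothness and properness pass to tensor products and to crossed products by finite groups. The class $\Omega\otimes\Omega$ is $S_2$-invariant because $\Omega$ is even. So for any $A^{[2]}$-bimodule $M$, cap product with it gives an isomorphism
$$HH^*(A^{[2]},M)=HH^*(A^2,M)^{S_2}\cong HH_*(A^2,M)_{S_2}=HH_*(A^{[2]},M).$$
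This proves the Calabi–Yau property.

The invariant cochains of $\mathscr A^2$ with values in $\mathscr A^{[2]}$ form a dg subalgebra of the Hochschild complex of $\mathscr A^{[2]}$. The inclusion is a quasi-isomorphism modulo $\mathfrak m$, hence a quasi-isomorphism. Thus
$$HH^*(\mathscr A^{[2]})=\big(HH^*(\mathscr A^2)\oplus\mathcal T\big)^{S_2},\qquad\mathcal T=HH^*(\mathscr A^2,\mathscr A^2g).$$
Extending normalized cochains from either factor gives a ring map $B\otimes_RB\to HH^*(\mathscr A^2)$. It is an isomorphism by the Künneth formula for $A$ and Nakayama's lemma. The formula for the Kodaira–Spencer map follows by differentiating the differential and the curvature of $\mathscr A^2$.

A class $z\in HH^*(\mathscr A^2)$ acts naturally on every bimodule, both from the left and from the right. On the diagonal the two actions agree. On $\mathscr A^2g$, the right action of $z$ is the left action of $g(z)$. Elements of $\mathcal T$ are morphisms between these two bimodules, so $z-g(z)$ annihilates $\mathcal T$. This is the usual twisted commutativity; compare [Shk]. Hence $B\otimes_RB$ acts on $\mathcal T$ through $B$.

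On the central fiber we have $g$-equivariant isomorphisms of modules
$$HH^*(A^2,A^2g)\cong HH_*(A^2,A^2g)\cong HH_*(A).$$
The action of $g$ on the last two spaces is trivial, since an automorphism acts trivially on the Hochschild homology twisted by itself. The space $HH_*(A)$ is even and free of rank one over $HH^*(A)$.

It follows that $\mathcal T$ is $R$-free with this reduction, and so is free of rank one over $B$. The involution $g$ of $\mathcal T$ is trivial modulo $\mathfrak m$, hence trivial. ∎

**The symmetric square of a double point.** Let $\mathfrak p$ be the maximal ideal of $\mathcal O$, and let $k=\mathcal O/\mathfrak p$. Let $B'=\mathcal O[y]/(y^2-\delta)$ be the given factor. By Lemma 4.1, $HH^*(\mathscr A^{[2]})\otimes_R\mathcal O$ has the rank five direct factor
$$Z=(B'\otimes B')^{S_2}\oplus B'\sigma.$$
With $w=y\otimes1+1\otimes y$, we have
$$(B'\otimes B')^{S_2}=\mathcal O[w]/(w^3-4\delta w),\qquad B'\sigma=\big(\mathcal O[w]/(w^2-4\delta)\big)\sigma.$$

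**Lemma 4.2.** *We have $\sigma^2=vw$ for a unit $v$. Consequently $Z=\mathcal O[T]/(P_0)$, with $T$ mapping to $\sigma$ and $P_0$ monic. Moreover $P_0(0)=0$, and $P_0'(0)$ is a unit multiple of $\delta$.*

*Proof.* The element $\sigma^2$ lies in the first summand and is killed by $w^2-4\delta$. So $\sigma^2=vw$ for some $v$ in that summand.

The algebra $HH^*(\mathscr A^{[2]})$ is Frobenius over $R$, because it is free and its central fiber is Frobenius. Therefore the local algebra
$$Z/\mathfrak pZ=k[w]/(w^3)\oplus\big(k[w]/(w^2)\big)\sigma$$
has a one-dimensional socle. If $v$ were not a unit, both $w^2$ and $w\sigma$ would lie in the socle. So $v$ is a unit, and $\sigma$ generates $Z$ as an $\mathcal O$-algebra.

Finally, $Z/(\sigma)=\mathcal O$ and $Z/(\sigma^2)=Z/(w)=\mathcal O\oplus(\mathcal O/\delta)\sigma$. These give the two assertions about $P_0$. ∎

**Proof of Theorem 1.2.** Choose a vector field $\partial$ on $R$ with constant coefficients such that

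- $\partial\mathfrak p\not\subset\mathfrak p$;
- the component of $\kappa(\partial)$ in $B'$ is $\alpha+\gamma y$, with $\gamma$ a unit.

Each condition excludes a proper linear subspace, the second by versality. By Lemmas 4.1 and 4.2, the Kodaira–Spencer class of $\partial$ for $\mathscr A^{[2]}$ has component
$$2\alpha+\gamma w=2\alpha+\gamma v^{-1}\sigma^2\tag{4.1}$$
in $Z$. The essential point is that this has no linear term in $\sigma$.

Since $HH^{\rm odd}(\mathscr A^{[2]})=0$, we can extend $\mathscr A^{[2]}$ to a deformation over $R[[\tau]]$ with $\kappa(\partial_\tau)=\sigma$ at $\tau=0$. Over $\mathcal O[[\tau]]$, the factor $Z$ lifts to a direct factor
$$\tilde Z=\mathcal O[[\tau]][T]/(P)$$
of the Hochschild cohomology. Here $T$ maps to the component $\tilde\sigma$ of $\kappa(\partial_\tau)$, and $P$ is a monic lift of $P_0$.

Write the component of $\kappa(\partial)$ as $Y(\tilde\sigma)$, with $Y\in\mathcal O[[\tau]][T]$. By (4.1) we may choose $Y$ so that, at $T=\tau=0$, the derivative $Y_T$ vanishes and $Y_{TT}$ is a unit.

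As $\delta\neq0$, the algebra $Z$ is generically étale, and hence so is $\tilde Z$. Proposition 2.3 for $A^{[2]}$ gives
$$\partial\tilde\sigma=\partial_\tau\big(Y(\tilde\sigma)\big).$$
Differentiating $P(\tilde\sigma)=0$ gives $P_T\,\partial\tilde\sigma=-\partial P$ and $P_T\,\partial_\tau\tilde\sigma=-P_\tau$, where $\partial P$ denotes the coefficientwise derivative. Combining these, we obtain a polynomial identity
$$\partial P-Y_TP_\tau+Y_\tau P_T=QP\tag{4.2}$$
for some $Q\in\mathcal O[[\tau]][T]$.

Let $a,b\in\mathcal O$ be the values of $P_T$ and $P_\tau$ at $T=\tau=0$. By Lemma 4.2, $a$ is a unit multiple of $\delta$, so $a\neq0$. Evaluating (4.2) at $T=\tau=0$ shows that $Y_\tau$ vanishes there.

Now differentiate (4.2) once in $T$, and separately once in $\tau$. Evaluating at $T=\tau=0$ gives
$$\partial a=(Q-Y_{T\tau})\,a+Y_{TT}\,b,\qquad \partial b=-Y_{\tau\tau}\,a+(Q+Y_{T\tau})\,b.$$

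Thus the nonzero ideal $(a,b)$ is preserved by $\partial$. But $\partial$ lowers the valuation of every nonzero non-unit of $\mathcal O$ by exactly one. So $(a,b)=\mathcal O$, and since $a\in\mathfrak p$, the element $b$ is a unit.

The first equation now shows that $\partial a$ is a unit. Hence $a$, and with it $\delta$, has valuation one. ∎

## 5. Coxeter groups and the classification

In this section we prove the main result. Let $A$ satisfy the hypotheses of Theorem 1.1. Choose a semi-free model and a versal cdg deformation $\mathscr A$ over $R$.

**The Lyashko–Looijenga map.** Let
$$\lambda^\mu+a_1\lambda^{\mu-1}+\cdots+a_\mu$$
be the characteristic polynomial of $U$ on $B$. Denote its roots by $u_1,\dots,u_\mu$. The image of $U$ under the ring map $B\to H(A)$ is zero. Since $B$ is local, all the $a_j$ lie in $\mathfrak m$.

**Lemma 5.1.** *The algebra $A$ is simple if and only if $R/(a_1,\dots,a_\mu)$ is finite dimensional. In that case the $u_i$ are distinct and $HH^{\rm odd}(A)=0$.*

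*Proof.* The pull-back of $\mathscr A$ along an arc $R\to\mathbb C[[t]]$ is $\mu$-constant exactly when the arc kills every $a_j$. A nonconstant arc has nonzero Kodaira–Spencer class, so it gives a nontrivial deformation. A nonconstant arc killing the $a_j$ exists exactly when $R/(a_1,\dots,a_\mu)$ has positive Krull dimension. This proves the equivalence.

If $A$ is simple, then $R$ is finite over the power series ring $\mathbb C[[a_1,\dots,a_\mu]]$, which it contains. So the $u_i$ are distinct and $B$ is reduced.

For the last claim we use the argument of [HMT]. A product of two odd classes of $HH^*(\mathscr A)$ has square zero, so it vanishes. The Frobenius pairing is even and nondegenerate, so there are no odd classes. ∎

We recall the result of Hertling that we need. A generically semisimple F-manifold is called *simple* if its germs fall into finitely many isomorphism classes.

**Theorem 5.2** ([Her, Theorem 18.3]). *An irreducible germ of a simple F-manifold whose tangent algebra is Frobenius is isomorphic to the germ at $0$ of the orbit space of an irreducible finite Coxeter group.*

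On the orbit space, multiplication by the standard Euler field degenerates exactly along the image of the reflection hyperplanes. In types $A$, $D$, $E$, the orbit space is the F-manifold of the corresponding simple singularity. Its spectrum is the critical locus of the unfolding, which is smooth [Her, Chapters 16 and 18].

**Proposition 5.3.** *If $A$ is simple, its F-manifold is that of an irreducible finite Coxeter group.*

*Proof.* By Lemma 5.1 and Proposition 2.3, the eigenvalues of $\kappa(X)$ are the $X(u_i)$. So generically the $u_i$ are coordinates, and the fields $\partial/\partial u_i$ are the idempotents of the product. The vector field $E=\kappa^{-1}(U)$ satisfies $E(u_i)=u_i$. Hence it is an Euler field, and $E(a_j)=ja_j$.

The field $E$ preserves the radical $\mathfrak m$ of $(a_1,\dots,a_\mu)$, so it has a Jordan decomposition. Its nilpotent part kills the $a_j$. Since $R$ is finite over $\mathbb C[[a_1,\dots,a_\mu]]$, the nilpotent part is zero. Thus $E=\sum\omega_it_i\partial_i$ in suitable coordinates.

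Some $a_j$ is nonzero on the $t_i$-axis, so it contains a pure power of $t_i$. This shows that $\omega_i$ is a positive rational number. The $a_j$ and the structure constants of the product are homogeneous, and so they are polynomials. We obtain an F-manifold $M=\mathbb C^\mu$ with a finite map
$$\Lambda=(a_1,\dots,a_\mu):M\to\mathbb C^\mu.$$

Where the $u_i$ are distinct, the forms $du_i$ are the characters of the tangent algebra. So $\Lambda$ is unramified there, and it determines the product.

Consider the germ of the target at a given polynomial, together with the product defined away from its discriminant. By translating each cluster of roots, we see that this germ depends only on the multiplicities of the roots. Each germ of $M$ is a normal cover of such a germ, of degree at most $\deg\Lambda$, unramified away from the discriminant. There are finitely many such covers, because the local fundamental groups are finitely generated.

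Hence $M$ is simple. Its tangent algebra at $0$ is the local Frobenius algebra $HH^*(A)$, so Theorem 5.2 applies. ∎

Euler fields on an irreducible generically semisimple germ differ by constant multiples of the unit field $e$. So $E$ is the standard Euler field, and $\mathcal D=\{a_\mu=0\}$ is the image of the reflection hyperplanes.

**Proposition 5.4.** *The Coxeter group has type $A$, $D$ or $E$.*

*Proof.* Let $f$ be an irreducible factor of the polynomial $\prod_{i<j}(u_i-u_j)^2$, and let $\ell$ be its multiplicity. Being weighted homogeneous, $f$ stays irreducible in $R$. Let $\mathcal O$ be the completed local ring at $(f)$.

Since $\Lambda$ is finite, exactly two roots, say $u_1$ and $u_2$, coincide at the generic point of $\{f=0\}$. By Hensel's lemma they correspond to a factor $\mathcal O[y]/(y^2-\delta)$ of $B\otimes_R\mathcal O$, with $\delta\neq0$.

Write $U=\alpha+\beta y$ in this factor. Then $\ell=\operatorname{ord}(\beta^2\delta)$, and
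$$\kappa(X)=X(U)=X(\alpha)+\frac{X(\beta^2\delta)}{2\beta\delta}\,y.$$
The minimal order of $X(\beta^2\delta)$ over all $X$ is $\ell-1$. Since $\kappa$ is an isomorphism, $\ell-1=\operatorname{ord}(\beta\delta)$. Therefore $\operatorname{ord}\beta=1$ and $\ell=2+\operatorname{ord}\delta$. By Theorem 1.2,
$$\ell\in\{2,3\}.$$

We have $e(u_i)=1$. So each hypersurface $\{f=0\}$ is invariant under the flow of $e$, while $\mathcal D$ meets each orbit in a discrete set. The singular locus of $\mathcal D$ lies in the union of these hypersurfaces. A component of it of dimension $\mu-2$ therefore sweeps out an open part of one of them. At a general point of that component, $\mathcal D$ has the equation
$$(u_1+u_2)^2=(u_1-u_2)^2=\text{unit}\cdot f^\ell.$$
Here $u_1+u_2$ and $f$ are part of a coordinate system. So the transversal singularity of $\mathcal D$ is a node or a cusp.

On the other hand, take two simple reflections whose product has order $m$. Along the image of their common fixed space, the transversal singularity of $\mathcal D$ is the dihedral discriminant $p^2=q^m$. Hence $m\leq3$, and the group is simply laced. ∎

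**Proof of Theorem 1.1.** Suppose that $A$ is simple. By Propositions 5.3 and 5.4, $B$ is a regular local ring, and $HH^*(A)\cong\mathsf{Jac}(W_0)$ for a simple singularity $W_0$.

Adding a function $q\in\mathfrak m$ to the curvature does not change $B$, and it replaces $\kappa_i=\kappa(\partial_i)$ by $\kappa_i+\partial_iq$. With a linear $q$ we arrange that all $\kappa_i$ lie in the maximal ideal of $B$.

The functions $(t_i,\kappa_i)$ embed $\operatorname{Spf}B$ in the cotangent bundle of $M$. The image is Lagrangian, because $\sum\kappa_i\,dt_i=dU$. Its tangent space is transverse to the graph of a general symmetric matrix. So after adding a general quadratic $q$, the $\kappa_i$ generate the maximal ideal of $B$.

By Theorem 3.1, $A$ is Morita equivalent to some $\mathsf{MF}(W)$. By [Dyc],
$$\mathsf{Jac}(W)\cong HH^*(A)\cong\mathsf{Jac}(W_0).$$
This ring determines the Milnor number and the corank of $W$. In corank two, it also determines the dimension of the span of the partial derivatives of the residual cubic form. Arnold's normal forms [Arn] now give:

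- in corank at most one, $W$ has type $A_\mu$;
- if that span has dimension two, $W$ has type $D_\mu$;
- if it has dimension one, then $\mu\le8$ and $W$ has type $E_\mu$.

So $W$ is simple, of the same type as $W_0$.

Conversely, let $W$ be simple. By [Tu], its miniversal unfolding gives a versal deformation of $\mathsf{MF}(W)$, and the $u_i$ are the critical values up to sign. These vanish simultaneously only at the origin [Loo]. By Lemma 5.1, $\mathsf{MF}(W)$ is simple. ∎

**Proof of Corollary 1.3.** The F-manifold is irreducible and generically semisimple. So $A$ is connected, and by Proposition 2.3 the field $\kappa^{-1}(U)$ is the standard Euler field. The map $\Lambda$ of a Coxeter orbit space is finite [Bes], so $A$ is simple by Lemma 5.1. Proposition 5.4 and the proof above now apply to the given group. ∎

**Remark 5.5.** The Calabi–Yau condition cannot be dropped. The path algebra of any tree quiver has $HH^*=\mathbb C$, so it has no nontrivial $\mu$-constant deformation.
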